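# Robust non-uniform hyperbolicity with any simple Lyapunov spectrum, in every homotopy class of self-coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a self-covering of degree $d\ge2$ of a closed manifold of dimension $n\ge 2$. We show that every list $\lambda_1>\dots>\lambda_n$ with $0<\sum\lambda_i\le\log d$ is the Lyapunov spectrum of a smooth volume-preserving map homotopic to $g$. This map is $C^1$-stably exponentially mixing and robustly has no dominated splitting. In particular, the open set of non-uniformly hyperbolic endomorphisms of Andersson, Carrasco and Saghin meets every homotopy class of non-invertible coverings of $\mathbb T^2$. We also prove that all $C^{1+\alpha}$ maps in that open set are exponentially mixing.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$, not necessarily orientable, whose volume $m$ has total mass one. Let $\mathcal E$ be the space of non-invertible $C^1$ local diffeomorphisms of $M$ preserving $m$, with the $C^1$ topology. The *degree* of a covering is its number of sheets. We write $J_f=|\det Df|$, and $\chi_1\ge\dots\ge\chi_n$ for the Lyapunov exponents. "Smooth" means $C^\infty$.

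### Previous results

For $M=\mathbb T^2$, Andersson, Carrasco and Saghin [ACS] introduced
$$C_\chi(f)=\sup_N\frac1N\inf_{x,\,|v|=1}\sum_{f^Ny=x}\frac{\log|Df^N(y)^{-1}v|}{J_{f^N}(y)},\qquad \mathcal U=\{f\in\mathcal E:C_\chi(f)>0\}.$$
The set $\mathcal U$ is open, and its elements satisfy $\chi_2<0<\chi_1$ almost everywhere. The main theorem of [ACS] says that $\mathcal U$ meets the homotopy class of an integer matrix $E$ if $E$ is not a homothety and $|\det E|/\gcd(e_{ij})>4$. Their examples are stably ergodic if $\pm1$ is not an eigenvalue of $E$. The best later results known to me are these.

* Janeiro [J] treated $E=k\,\mathrm{Id}$ with $|k|\ge5$. Ramírez and Vivas [RV] treated all non-homotheties with $|\det E|>2$. This left all classes with $|\det E|=2$, and the homotheties with $|k|=2,3,4$.
* Lima, Obata and Poletti [LOP] proved stable ergodicity in $\mathcal U$ under a transitivity condition, which holds when $\pm1$ is not an eigenvalue. When it is an eigenvalue, [RV] gives examples for large degree, with ergodicity stable in the $C^2$ topology.
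* Andersson [A] showed that in every class on $\mathbb T^n$ the *integrated* exponents can be made nearly equal. In certain classes he also constructed stably ergodic maps with all exponents positive.

### New results

We call $f$ *exponentially mixing* if for every $\gamma\in(0,1)$ there are $C>0$ and $\theta<1$ with
$$\Big|\int u\cdot v\circ f^j\,dm-\int u\,dm\int v\,dm\Big|\le C\theta^j\|u\|_{C^\gamma}\|v\|_{L^2}\qquad (j\ge0).$$
Dominated splittings are understood over the inverse limit of $f$.

**Theorem A.** *Let $g:M\to M$ be a smooth covering of degree $d\ge2$. Let $\lambda_1>\dots>\lambda_n$ satisfy $0<\sum\lambda_i\le\log d$, and let $\varepsilon>0$. There is a smooth $f\in\mathcal E$, homotopic to $g$ through coverings, whose Lyapunov exponents equal $\lambda_1,\dots,\lambda_n$ almost everywhere. It has a neighbourhood $\mathcal V\subset\mathcal E$ with the following properties.*

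*(a) Every $C^{1+\alpha}$ map in $\mathcal V$, for any $\alpha>0$, is exponentially mixing and has $|\chi_i-\lambda_i|<\varepsilon$.*

*(b) The integrated exponents $\int\chi_i\,dm$ are continuous on $\mathcal V$.*

*(c) No map in $\mathcal V$ has a dominated splitting.*

*(d) If $\sum\lambda_i=\log d$, then every map in $\mathcal V$ has $|\chi_i-\lambda_i|<\varepsilon$ almost everywhere. If also $n=2$, then $C_\chi>-\lambda_2-\varepsilon$ on $\mathcal V$.*

*If $g\in\mathcal E$ and $\int\log J_g\,dm=\sum\lambda_i$, then $f$ can be taken arbitrarily $C^0$-close to $g$. If moreover $g$ is a linear map of $\mathbb T^n$, then $f$ and the homotopy can be taken real analytic.*

The condition on the sum is necessary. Invariance of $m$ means that $\sum_{fy=x}J_f(y)^{-1}=1$ for all $x$. Hence $J_f>1$, and
$$\int\sum_i\chi_i\,dm=\int\log J_f\,dm=\int\sum_{fy=x}\frac{\log J_f(y)}{J_f(y)}\,dm(x)\in(0,\log d].\tag{1}$$
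The value $\log d$ occurs only when $J_f\equiv d$. So Theorem A determines all simple spectra of ergodic conservative maps in every class. Spectra with repeated exponents are only approximated here.

Following the terminology of [DD], call $f\in\mathcal E$ *coexpanding on average* if, for some $N$,
$$\sum_{f^Ny=x}\frac{\log|Df^N(y)^*\xi|}{J_{f^N}(y)}>0\quad\text{for all }x\in M\text{ and all unit }\xi\in T_x^*M .$$

**Theorem B.** *Every $C^{1+\alpha}$ map in $\mathcal E$ that is coexpanding on average is exponentially mixing.*

No transitivity is assumed. In dimension two, if the unit covector $\xi$ annihilates the unit vector $v$, then
$$|Df^N(y)^*\xi|=J_{f^N}(y)\,|Df^N(y)^{-1}v|.\tag{2}$$
So all maps in $\mathcal U$ are coexpanding on average. Theorem A(d) with $\lambda_2+\varepsilon<0$ and Theorem B therefore give the following.

**Corollary C.** *For every integer $2\times2$ matrix $E$ with $|\det E|\ge2$, the set $\mathcal U$ contains maps real analytically homotopic to $E$. Every $C^{1+\alpha}$ map in $\mathcal U$ is exponentially mixing, and hence $C^1$-stably ergodic.*

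Corollary C answers Questions 1 and 2 of [ACS] completely. Theorem A answers their flexibility Questions 6 and 7 for distinct exponents. It also provides the higher-dimensional examples they ask for: $C^1$-open sets with no zero exponent and any number $0,\dots,n-1$ of negative exponents. Taking all $\lambda_i$ near $(\log d)/n$ gives the almost-everywhere, stably ergodic version of Andersson's result in every class.

### Method and credit

Theorem B rests on two inequalities. The first is a Lasota–Yorke inequality on a Sobolev space, of the kind proved by Tsujii [T] and, for random diffeomorphisms, by DeWitt and Dolgopyat [DD]. By itself it gives only finitely many ergodic components. (In the random setting, [DDZ] obtains ergodicity from a stronger hypothesis and a Kakeya estimate.) The second inequality forces invariant sets to be too regular to be non-trivial. It uses truncated weights, as radial estimates in microlocal analysis do.

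For Theorem A we compose $g$ with shears whose derivative is prescribed outside a set of size $\varepsilon$ and is $O(1/\varepsilon)$ on that set. This trade-off is used in [A] for integrated exponents. The main new step is Lemma 4. With a suitable random phase in the shear, the backward orbits of *every* point rarely visit the exceptional set, even in degree two. The derivative along backward orbits then imitates a random matrix product of our choice. As in [BKR], a topological argument gives the exact spectrum.

## 2. The backward chain

For $f\in\mathcal E$ let
$$P_fu(x)=\sum_{fy=x}\frac{u(y)}{J_f(y)}.$$
This is the $L^2$-adjoint of the isometry $Uu=u\circ f$. It is also the transition operator of a Markov chain $x_0,x_1,\dots$ with $f(x_{i+1})=x_i$. We write $\mathbb E_x$ for expectation given $x_0=x$. When $x_0$ has law $m$, the path space is the natural extension of $(f,m)$.

Put $\bar Df=J_f^{-1/n}Df$. Its exponents are $\bar\chi_i=\chi_i-\frac1n\sum_j\chi_j$. For $1\le k<n$ let
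$$S_k=\bar\chi_1+\dots+\bar\chi_k,\qquad A_N=\wedge^k\big(\bar Df^N(x_N)\big)^*:\ \wedge^kT^*_{x_0}M\to\wedge^kT^*_{x_N}M .$$
Let $G_k$ be the compact space of pairs $(x,\zeta)$ with $\zeta\in\wedge^kT_x^*M$ decomposable and of norm one. Define
$$L_k^-(f)=\sup_N\frac1N\min_{G_k}\mathbb E_x\log|A_N\zeta|,\qquad L_k^+(f)=\inf_N\frac1N\max_{x}\mathbb E_x\log\|A_N\| .$$
By the Markov property the minima are superadditive and the maxima are subadditive, so both quantities are limits as $N\to\infty$. On $\mathcal E$, the function $L_k^-$ is lower semicontinuous and $L_k^+$ is upper semicontinuous.

**Lemma 1.** *(i) $L_k^-(f)\le S_k\le L_k^+(f)$ almost everywhere.*

*(ii) If $\chi_k-\chi_{k+1}>L_k^+(f)-L_k^-(f)$ almost everywhere, then $\int S_k\,dm$ is continuous at $f$.*

The proof of (ii) follows Furstenberg and Kifer [FK]; compare [ACS, Theorem B].

*Proof.* Apply Oseledets' theorem on the natural extension. For almost every path, $\frac1N\log\|A_N\|\to S_k(x_0)$. Bounded convergence gives (i). Also, for almost every path and every $\zeta\ne0$, the limit
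$$r=\lim_N\tfrac1N\log|A_N\zeta|$$
exists and is a sum of $k$ of the numbers $\bar\chi_i(x_0)$ with distinct indices.

Consider the Feller chain $(x_N,A_N\zeta/|A_N\zeta|)$ on $G_k$. Cesàro averaging produces stationary measures that project to $m$. For any such measure $\nu$, with $\psi_f(x,\zeta)=\mathbb E_x\log|A_1\zeta|$, we have
$$\int\psi_f\,d\nu=\mathbb E_\nu\, r\le\int S_k\,dm.\tag{3}$$
Cut time into blocks of a fixed length and apply the strong law for bounded martingale differences. This gives $r\ge L_k^-$ almost surely. Under the hypothesis of (ii), every possible value of $r$ other than $S_k$ is at most $S_k-(\chi_k-\chi_{k+1})<L_k^-$. So (3) is an equality for $f$.

Let $f_j\to f$, and choose such stationary measures $\nu_j$ for $f_j$. Every accumulation point of $(\nu_j)$ is stationary for $f$ and projects to $m$. Since $\psi_{f_j}\to\psi_f$ uniformly, (3) gives lower semicontinuity of $\int S_k\,dm$ at $f$. Upper semicontinuity follows from $\int S_k\,dm=\inf_N\frac1N\int\log\|\wedge^k\bar Df^N\|\,dm$. ∎

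## 3. Proof of Theorem B

Let $f$ be as in Theorem B and write $P=P_f$. For $s>0$ put
$$\Theta_N=\max_{x,\,|\xi|=1}\mathbb E_x\,|Df^N(x_N)^*\xi|^{-2s}.$$
This sequence is submultiplicative. For the $N$ in the definition of coexpansion, Taylor expansion in $s$ gives $\Theta_N<1$ for all small $s$. Fix any such $s<\min(\alpha,1/2)$. Then $\Theta_N\to0$.

Call $w:(0,\infty)\to(0,\infty)$ *admissible* if $w(1)=1$ and
$$a^{2s}w(t)\le w(at)\le a^{3/2}w(t)\qquad(a\ge1,\ t>0).$$
Put $\kappa_w(\rho)=\rho^{-n}w(1/\rho)$ and
$$Q_w(u)=\iint|u(x)-u(x')|^2\,\kappa_w(\operatorname{dist}(x,x'))\,dm(x)\,dm(x').$$
For all admissible $w$,
$$\kappa_w(\rho)\le\rho^{-n}\max(\rho^{-3/2},\rho^{-2s}).\tag{4}$$
We write $Q$ for $Q_w$ when $w(t)=t^{2s}$. Then $\|u\|_2^2+Q(u)$ is the squared norm of the Sobolev space $H^s$. The weight $t^{3/2}$ gives $H^{3/4}$.

**Lemma 2.** *There is $C_0=C_0(n,s)$, and for each $N$ a constant $C_N$, such that for all $u\in L^2$,*
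$$Q(P^Nu)\le C_0\Theta_N\,Q(u)+C_N\|u\|_2^2.\tag{5}$$
*If $\Theta_N\le1/2$, then also, for every admissible $w$,*
$$Q_w(u)\le C_0\Theta_N\,Q_w(u\circ f^N)+C_N\|u\|_2^2.\tag{6}$$

*Proof.* Fix $N$ and put $F=f^N$. For two quadratic forms, write $X\simeq Y$ if each is at most $C(n,s)$ times the other plus $C_N$ times the squared $L^2$ norm. No constant below depends on $w$.

*Step 1: Euclidean space.* By Plancherel's theorem, the analogue of $Q_w(v)$ on $\mathbb R^n$ is the integral of $|\hat v(\xi)|^2$ against
$$\int|e^{i\xi\cdot z}-1|^2\kappa_w(|z|)\,dz=\int|e^{iz_1}-1|^2\,|z|^{-n}\,w(|\xi|/|z|)\,dz .$$
The ratio $w(|\xi|/|z|)/w(|\xi|)$ lies between $|z|^{-2s}$ and $|z|^{-3/2}$. So this multiplier is comparable to $w(|\xi|)$, with constants depending only on $n$ and $s$.

*Step 2: localization.* Let $\phi_a$ be finitely many real Lipschitz functions with $\sum\phi_a^2=1$. We use the standard localization identity
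$$\sum_a|\phi_au(x)-\phi_au(x')|^2=|u(x)-u(x')|^2+\operatorname{Re}\big(u(x)\overline{u(x')}\big)\sum_a(\phi_a(x)-\phi_a(x'))^2 .$$
By (4), it gives
$$\sum_aQ_w(\phi_au)=Q_w(u)+O(\|u\|_2^2),\tag{7}$$
with a constant that depends on the $\phi_a$ but not on $w$.

*Step 3: linearization.* For $x\in M$ and $y\in F^{-1}x$, put $D_y=DF(y)$ and $p_y=1/J_F(y)$. Choose $\delta>0$ so small that, for all such $x$ and $y$:

* $\exp_x$ is 2-bi-Lipschitz on $B(0,2\delta)$, and $F$ has an inverse branch $g_y$ on $B(x,2\delta)$ with $g_y(x)=y$;
* the map $g_y\circ\exp_x\circ D_y$, whose derivative at $0$ is the identity, is 2-bi-Lipschitz on $D_y^{-1}B(0,2\delta)$;
* $J_F(y)/J_F\le2$ on the image of $g_y$.

Let $v$ be supported in $B(x,\delta)$. Let $\hat v$ be its Fourier transform in the chart $\exp_x$. Let $v^y$ equal $v\circ F$ on the image of $g_y$ and vanish elsewhere. Then
$$Q_w(v)\simeq\int w(|\xi|)\,|\hat v|^2d\xi,\qquad Q_w(v^y)\simeq p_y\int w(|D_y^*\xi|)\,|\hat v|^2d\xi.\tag{8}$$
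Indeed, a 2-bi-Lipschitz change of variables alters the measure and the kernel by factors bounded in terms of $n$. Pairs with one point in the support and the other outside the chart are at distance bounded below, so by (4) they contribute $O(\|v\|_2^2)$. In the second chart, $v^y$ becomes $(v\circ\exp_x)\circ D_y$. Step 1 and a linear change of variables now give (8).

Choose the $\phi_a$ supported in balls $B(x_a,\delta)$. The Lipschitz functions $\phi_a^y$, for $y\in F^{-1}x_a$, also have squares summing to one. So (7) applies to them too.

*Step 4: proof of (5).* Put $\beta_y=\min(2,J_F(y)/J_F)$ and $v_{a,y}=\phi_a\cdot(\beta_yu)\circ g_y$. Then
$$\phi_aP^Nu=\sum_yp_yv_{a,y},\qquad (v_{a,y})^y=\beta_y\phi_a^yu .$$
By Cauchy–Schwarz,
$$|\xi|^{2s}\Big|\sum_yp_y\hat v_{a,y}\Big|^2\le\Theta_N\sum_yp_y|D_y^*\xi|^{2s}|\hat v_{a,y}|^2 .$$
Since $\beta_y$ is $\alpha$-Hölder and $s<\alpha$, we have $Q(\beta_yv)\le8Q(v)+C_N\|v\|_2^2$. Integrating in $\xi$ and using (8), we get
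$$Q(\phi_aP^Nu)\le C(n,s)\,\Theta_N\sum_yQ(\phi_a^yu)+C_N\|u\|_2^2.$$
Sum over $a$ and use (7).

*Step 5: proof of (6).* Fix $\xi\ne0$. By Markov's inequality, the points $y$ with $(|D_y^*\xi|/|\xi|)^{2s}\ge1/(2\Theta_N)\ge1$ have total weight at least $1/2$. By admissibility,
$$\sum_yp_y\,w(|D_y^*\xi|)\ge\frac{w(|\xi|)}{4\Theta_N}.$$
Apply (8) to $v=\phi_au$, for which $v^y=\phi_a^y\cdot(u\circ F)$. This gives
$$Q_w(\phi_au)\le C(n,s)\,\Theta_N\sum_yQ_w\big(\phi_a^y\cdot (u\circ F)\big)+C_N\|u\|_2^2.$$
Sum over $a$ and use (7). ∎

*Proof of Theorem B.* The operator $P$ has norm one on $L^2$, and $H^s$ embeds compactly in $L^2$. By (5), $P$ is bounded on $H^s$, and $\|P^Nu\|_{H^s}\le\frac12\|u\|_{H^s}+C\|u\|_2$ for some $N$. The theorem of Ionescu Tulcea and Marinescu (see [H]) gives an invariant decomposition $H^s=\mathcal A\oplus\mathcal B$. Here $\mathcal A$ is finite-dimensional and spanned by eigenfunctions with eigenvalues of modulus one, and $P|_{\mathcal B}$ has spectral radius less than one. We show that $\mathcal A$ consists of constants.

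Let $u\in H^s$ satisfy $Pu=zu$ with $|z|=1$. Since $UP$ is an orthogonal projection and $\|UPu\|_2=\|u\|_2$, we have $UPu=u$. Thus $u\circ f=\bar zu$. For $T\ge1$ the weight
$$w_T(t)=\min(t^{3/2},Tt^{2s})$$
is admissible, and $Q_{w_T}(u\circ f^N)=Q_{w_T}(u)\le TQ(u)<\infty$. Choose $N$ with $\max(1,C_0)\Theta_N\le1/2$. Then (6) gives $Q_{w_T}(u)\le2C_N\|u\|_2^2$ for every $T$. By monotone convergence, $u\in H^{3/4}$. Hence $\mathcal A\subset H^{3/4}$.

Since $H^s$ is dense in $L^2$, we have $\operatorname{dist}_{L^2}(P^ju,\mathcal A)\to0$ for every $u\in L^2$. Hence $\mathcal A$ contains every $L^2$ eigenfunction of every power of $U$. In particular, if $u$ is the indicator of an $f^q$-invariant set, then $u\in H^{3/4}$. On compact subsets of a chart,
$$\int|u(x+h)-u(x)|\,dx=\int|u(x+h)-u(x)|^2dx=O(|h|^{3/2})=o(|h|).$$
So the distributional derivative of $u$ vanishes, and $u$ is constant because $M$ is connected. Thus every power of $f$ is ergodic.

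By ergodicity the eigenvalues of $U$ form a group, which is finite because $\dim\mathcal A<\infty$. Each eigenfunction is therefore invariant under a power of $f$, and so is constant. It follows that $\|P^ju-\int u\,dm\|_{H^s}\le C\theta^j\|u\|_{H^s}$ with $\theta<1$. Finally, $s$ can be taken arbitrarily small, and $C^\gamma\subset H^s$ for $s<\gamma$. ∎

## 4. Sets rarely visited by the backward chain

The construction must depend continuously on a parameter. Let $\mathbb B$ be a closed Euclidean ball and let $X=M\times\mathbb B$.

A *family* is a smooth map $F(x,t)=(f_t(x),t)$ with all $f_t\in\mathcal E$. We define $J_F$ and $P_F$ fibrewise. A *fibred diffeomorphism* is a smooth map $H(x,t)=(h_t(x),t)$ in which each $h_t$ is a volume-preserving diffeomorphism. Note that
$$J_{H\circ F}=J_F,\qquad P_{H\circ F}u=(P_Fu)\circ H^{-1}.\tag{9}$$
The *capacity* of a Borel set $K\subset X$ is the limit of a non-increasing sequence:
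$$\operatorname{cap}_F(K)=\lim_{j\to\infty}\ \sup_XP_F^j1_K .$$
A set $K\subset M$ is identified with $K\times\mathbb B$. This notion and Corollary 5 below are analogues of orbit capacity and the small boundary property [LW].

**Lemma 3.** *(i) Capacity is monotone and finitely subadditive, and $\operatorname{cap}_F(F^{-1}K)=\operatorname{cap}_F(K)$.*

*(ii) The set $\operatorname{Fix}F^k$ has capacity zero for each $k\ge1$.*

*(iii) If $K$ is compact and $\operatorname{cap}_F(K)<c$, then $K$ has a compact neighbourhood $K'$ such that $\operatorname{cap}_{H\circ F}(K')<c$ for every fibred diffeomorphism $H$ sufficiently $C^0$-close to the identity.*

*Proof.* Part (i) follows from positivity of $P_F$ and the identity $P_F(u\circ F)=u$.

For (ii), let $\beta=\max1/J_F<1$. Since $F^j$ is injective on $\operatorname{Fix}F^k$, we have $P_F^j1_{\operatorname{Fix}F^k}\le\beta^j$.

For (iii), fix $j$ with $\sup P_F^j1_K<c$. Take continuous functions $u_i\downarrow1_K$, each equal to one near $K$. The compact sets $\{P_F^ju_i\ge c\}$ decrease to the empty set, so $\max P_F^ju_i<c$ for some $i$. By (9), this inequality persists for $H\circ F$. Take $K'=\{u_i=1\}$. ∎

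**Random phases.** Fix a smooth function $\varphi:M\to\mathbb R$. Fix also a smooth function $\varrho$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\ell>0$, let $Z_\ell$ be a maximal $\ell$-separated subset of $M$. Let $\omega=(\omega_z)_{z\in Z_\ell}$ be independent uniform variables in $[0,1]$. Put
$$\Phi_\omega=\ell^{-2}\varphi+\vartheta_\omega,\qquad \vartheta_\omega(x)=\sum_{z\in Z_\ell}\omega_z\,\varrho\big(\operatorname{dist}(x,z)/\ell\big).$$
We use three properties.

* The derivatives of $\vartheta_\omega$ of order $r\le2$ are $O(\ell^{-r})$, uniformly in $\omega$.
* $\Phi_\omega(x)$ depends only on the $\omega_z$ with $\operatorname{dist}(x,z)\le2\ell$.
* For every $x$, the variable $\Phi_\omega(x)$ is uniform modulo $1$, because some $\omega_z$ has coefficient one.

**Lemma 4.** *Let $F$ be a family, and let $I\subset\mathbb R/\mathbb Z$ be a closed arc of length $\varepsilon\in(0,1/2)$. For each small $\ell$, let $H_\omega$ be fibred diffeomorphisms, continuous in $\omega$, such that:*

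*(H1) the maps $H_\omega^{\pm1}$ move points by at most $\ell$, and their Lipschitz constants are bounded independently of $\ell$ and $\omega$;*

*(H2) $H_\omega^{-1}(x,t)$ depends only on the $\omega_z$ with $\operatorname{dist}(x,z)\le3\ell$.*

*Then for every sufficiently small $\ell$ there is $\omega$ with $\operatorname{cap}_{H_\omega\circ F}\{\Phi_\omega\in I\}<6\varepsilon$.*

*Proof.* Write $G=H_\omega\circ F$ and $\beta=\max1/J_F<1$. All estimates hold for small $\ell$, uniformly in $\omega$ and in the base point.

*Constants.* There is $\Gamma\ge2$, independent of $\ell$ and $\omega$, with two properties. First, $F$ is $\Gamma$-Lipschitz. Second, lifting a shortest path from $q$ to $q'$ matches the preimages of $q$ with those of $q'$ at distance at most $\Gamma\operatorname{dist}(q,q')$, both for $F$ and for $G$.

Let $j$ be the largest integer with $\Gamma^j\le\ell^{-1/4}$. Distinct $F$-preimages of a point are at distance at least some $c>0$. So each set $F^{-k}q$ with $k\le j$ is $c\ell^{1/4}$-separated.

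Choose $k_0$ with $\sum_{k>k_0}\beta^k<\varepsilon$. By Lemma 3, the set $\bigcup_{k\le k_0}\operatorname{Fix}F^k$ has an open neighbourhood $W$, independent of $\ell$, with $\operatorname{cap}_G(W)<\varepsilon$ for small $\ell$.

Fix $q\in X\setminus W$. Call the points of $F^{-j}q$ *leaves*, and the points of $F^{-i}q$ with $0\le i<j$ *inner vertices*. They all lie in one fibre, which we identify with $M$. A leaf $y$ has weight $\pi_y=1/J_{F^j}(y)\le\beta^j$, and the weights sum to one.

*Step 1: comparing the two trees.* Match the backward $F$-paths from $q$ with the backward $G$-paths from $q$, one step at a time. The distances $e_i$ at depth $i$ satisfy $e_0=0$ and $e_{i+1}\le\Gamma(e_i+\ell)$. Hence
$$e_i\le2\Gamma^i\ell\le2\ell^{3/4}\qquad(i\le j).$$
Let $y^\omega\in G^{-j}q$ be the point matched with the leaf $y$. Since $\log J_F$ is Lipschitz and $j=O(\log(1/\ell))$, the $G$-weight of $y^\omega$ is $(1+o(1))\pi_y$.

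*Step 2: most leaves are far from all inner vertices.* Call a leaf $y$ *bad* if it lies within $\ell^{2/3}$ of an inner vertex, say of depth $i$. In that case its ancestor $F^iy$, of depth $k=j-i\ge1$, lies within $\Gamma^i\ell^{2/3}\le\ell^{5/12}$ of $q$.

By separation, at each depth $k\le j$ at most one vertex is this close to $q$. For $1\le k\le k_0$ there is none. Otherwise $\operatorname{dist}(q,F^kq)\le\Gamma^{k_0}\ell^{5/12}$, which is impossible on the compact set $X\setminus W$ for small $\ell$. So the bad leaves have total weight at most $\sum_{k>k_0}\beta^k<\varepsilon$.

*Step 3: independence.* Condition on all $\omega_z$ with $z$ within $\frac12\ell^{2/3}$ of an inner vertex. By (H2), Step 1 and induction on the depth, this determines every point $y^\omega$.

If $y$ is not bad, then $\Phi_\omega(y^\omega)$ now depends only on the $\omega_z$ with $\operatorname{dist}(z,y)\le2\ell^{3/4}+2\ell$. None of these variables has been conditioned on, and different leaves use disjoint sets of them. So for the leaves that are not bad, the variables $\Phi_\omega(y^\omega)$ are conditionally independent and uniform modulo $1$.

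Let $I'$ be the arc of length $2\varepsilon$ with the same centre as $I$. Since $\sum\pi_y^2\le\beta^j$, Hoeffding's inequality gives
$$\Pr\Big(\sum_{y\text{ not bad}}\pi_y\,1_{I'}(\Phi_\omega(y^\omega))>3\varepsilon\Big)\le\exp(-2\varepsilon^2\beta^{-j})\le\exp(-\ell^{-a})\tag{10}$$
for some $a>0$ independent of $\ell$ and $q$.

*Step 4: all points at once.* Take an $\ell^3$-dense subset of $X\setminus W$ whose cardinality is polynomial in $1/\ell$. By the union bound, some $\omega$ avoids the event in (10) for every $q$ in this subset. For these $q$, the points of $G^{-j}q$ with phase in $I'$ have total $G$-weight at most $(4+o(1))\varepsilon$.

Any $q'\in X\setminus W$ is within $\ell^3$ of such a $q$. The two $G$-trees match at distance at most $\Gamma^j\ell^3\le\ell^{11/4}$. Since $\Phi_\omega$ has Lipschitz constant $O(\ell^{-2})$, matched points have phases differing by $o(1)$. Their weights have ratio $1+o(1)$. Hence
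$$P_G^j1_{\{\Phi_\omega\in I\}}\le5\varepsilon+1_W\quad\text{on }X.$$
Applying further powers of $P_G$ and using $\operatorname{cap}_G(W)<\varepsilon$ finishes the proof. ∎

Now fix a smooth $f_0\in\mathcal E$, and let $F_0$ be the corresponding constant family. Call a Borel subset of $M$ *regular* if its boundary has zero $F_0$-capacity. By Lemma 3, the regular sets form an algebra that is stable under $f_0^{-1}$ and contains each periodic point as a singleton.

**Corollary 5.** *Every point has arbitrarily small regular open neighbourhoods. Hence $M$ has finite regular partitions of arbitrarily small diameter.*

*Proof.* For small $\varepsilon>0$ consider the set of $\psi\in C(M)$ with $\operatorname{cap}_{F_0}\{\psi=0\}<6\varepsilon$. It is open by Lemma 3(iii). It is also dense. Indeed, given a smooth $\varphi$, apply Lemma 4 with $H_\omega=\mathrm{id}$ and $0\in I$, and take $\psi=\ell^2\Phi_\omega=\varphi+O(\ell^2)$.

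By Baire's theorem, $\{\psi>0\}$ is regular for a dense set of $\psi$. Choose such a $\psi$ close to a function equal to $1$ at the given point and to $-1$ outside a small ball. ∎

## 5. Prescribing the derivative

Every point has a chart in which $m$ is Lebesgue measure. A *volume ball* is a set $U$ that is an open Euclidean ball in such a chart, the chart being defined near $\overline U$. Matrices on $U$ refer to this chart. Let $E_{ij}$ denote the matrix units.

A *fibred flow map* is the time-one map of a smooth vector field on $X$ that is tangent to the fibres $M\times\{t\}$ and divergence-free on each of them.

**Lemma 6.** *Let $F$ be a family, $U$ a volume ball, and $a:U\times\mathbb B\to\mathbb R$ a smooth function with compact support. Let $i\ne j$, $\varepsilon\in(0,1/2)$ and $\tau>0$. There are a fibred flow map $H$, whose field is supported in $\operatorname{supp}a$, and a compact set $K\subset M$, such that:*

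1. *$H$ moves points by less than $\tau$, and $\|Dh_t^{\pm1}\|\le2+2\|a\|_\infty/\varepsilon$ in the chart;*
2. *$\operatorname{cap}_{H\circ F}(K)<6\varepsilon$;*
3. *$\|Dh_t(h_t^{-1}x)-(\mathrm{Id}+a(x,t)E_{ij})\|<\tau$ for $x\in U\setminus K$ and $t\in\mathbb B$.*

*Proof.* Fix a closed arc $I$ of length $\varepsilon$. Choose a smooth $\Psi:\mathbb R/\mathbb Z\to\mathbb R$ with $\Psi''=1$ outside $I$ and $|\Psi''|\le2/\varepsilon$. Choose $\varphi$ equal to the $j$-th coordinate on $U$. Let $\Phi=\Phi_\omega$ and
$$S=\ell^4\,a\,\Psi(\Phi),\qquad Y=(\partial_jS)\,e_i-(\partial_iS)\,e_j .$$
The field $Y$ is divergence-free. Let $H_\omega$ be its time-one map.

In the following estimates, constants do not depend on $\ell$ or $\omega$. We have $\nabla\Phi=\ell^{-2}e_j+O(\ell^{-1})$ and $D^2\Phi=O(\ell^{-2})$. Hence
$$|Y|+|D_tY|=O(\ell^2),\qquad D_xY=a\,\Psi''(\Phi)E_{ij}+O(\ell).$$
This gives (H1). It also gives (H2), since $Y(x,t)$ involves only the $\omega_z$ with $\operatorname{dist}(x,z)\le2\ell$.

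In $Y\cdot\nabla\Phi$ the terms containing $\Psi'$ cancel, so
$$Y\cdot\nabla\Phi=\ell^4\,\Psi(\Phi)\,(\partial_ja\,\partial_i\Phi-\partial_ia\,\partial_j\Phi)=O(\ell^2).$$
Thus $a\Psi''(\Phi)$ varies by $O(\ell^2)$ along a trajectory of duration one. Since $E_{ij}^2=0$, the variational equation gives
$$Dh_t(h_t^{-1}x)=\mathrm{Id}+a(x,t)\,\Psi''(\Phi(x))\,E_{ij}+O(\ell).$$
The inverse matrix has the same form with the opposite sign. Take $\ell$ small, take $\omega$ from Lemma 4, and put $K=\{\Phi_\omega\in I\}$. ∎

**Proposition 7.** *Let $\{C_c\}$ be a finite regular partition of $M$, with each $\overline{C_c}$ contained in a volume ball $U_c$. Let $B_c:\overline{U_c}\times\mathbb B\to SL_n(\mathbb R)$ be smooth. For every $\delta>0$ there are a fibred diffeomorphism $H$, a compact set $K\subset M$ and a number $L\ge3$ such that:*

1. *$H$ moves points by less than $\delta$, and is a composition of fibred flow maps whose fields are compactly supported in the sets $\operatorname{int}C_c\times\mathbb B$;*
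2. *$\|Dh_t^{\pm1}\|\le L$ and $\operatorname{cap}_{H\circ F_0}(K)\cdot\log L<\delta$;*
3. *$\|Dh_t(h_t^{-1}x)-B_c(x,t)\|<\delta$ for $x\in C_c\setminus K$ and $t\in\mathbb B$.*

*Proof.* Each $B_c$ is a finite product of factors $\mathrm{Id}+a(x,t)E_{ij}$ with $a$ smooth and $i\ne j$. To see this, contract the convex domain to a point. This writes $B_c$ as a product of a constant matrix and finitely many smooth maps close to $\mathrm{Id}$. The constant matrix is a product of elementary matrices. Near $\mathrm{Id}$, Gaussian elimination has smooth coefficients and leaves a positive diagonal matrix of determinant one. That matrix is factored using
$$\operatorname{diag}(u,u^{-1})=\mathsf w(u)\mathsf w(-1),\qquad \mathsf w(u)=(\mathrm{Id}+uE_{12})(\mathrm{Id}-u^{-1}E_{21})(\mathrm{Id}+uE_{12}).$$

Let $r$ be the total number of factors over all $c$. If Lemma 6 is applied to one of the coefficients multiplied by any cutoff with values in $[0,1]$, then $\|Dh_t^{\pm1}\|\le C/\varepsilon$ in the Riemannian norm. Here $C\ge3$ depends only on the charts and the factorizations. Put $L=(C/\varepsilon)^r$, and fix $\varepsilon$ so small that
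$$(6r+1)\,\varepsilon\log L<\delta.$$

Next choose a compact neighbourhood $K_0$ of $\bigcup_c\partial C_c$ with $\operatorname{cap}_{F_0}(K_0)<\varepsilon$. Multiply the coefficients belonging to $B_c$ by a cutoff that equals one on $C_c\setminus K_0$ and has compact support in $\operatorname{int}C_c$. Each factor now extends by the identity to a smooth field of automorphisms of $TM$. List all $r$ factors so that those of each $B_c$ appear from right to left.

Starting from $H_0=\mathrm{id}$, we construct fibred diffeomorphisms $H_l$ and compact sets $K_l\supset K_0$ with
$$\operatorname{cap}_{H_l\circ F_0}(K_l)<(6l+1)\varepsilon .$$
Let $e_l$ be the supremum, over $x\notin K_l$ and $t\in\mathbb B$, of the distance between $Dh_{l,t}(h_{l,t}^{-1}x)$ and the composition of the first $l$ factors at $(x,t)$. Thus $e_0=0$.

Given $H_l$ and $K_l$, take a neighbourhood $K_l'\subset M$ from Lemma 3(iii). Apply Lemma 6 to the family $H_l\circ F_0$ and the next factor, obtaining $\tilde H$ and $\tilde K$. Take $\tau=\tau_l<1$ so small that the capacity bound for $K_l'$ persists, and that $x\notin K_l'$ implies $\tilde h_t^{-1}x\notin K_l$. Put
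$$H_{l+1}=\tilde H\circ H_l,\qquad K_{l+1}=K_l'\cup\tilde K.$$
The capacity bound follows from subadditivity. The chain rule gives $e_{l+1}\le C'(e_l+\tau_l)$, where $C'$ depends only on the cut-off factors, which were fixed before the induction. If all $\tau_l$ are small enough, then $H=H_r$ and $K=K_r$ satisfy 1–3. ∎

## 6. Imitating a random matrix product

From now on $\mathbb B$ is a closed ball in the hyperplane $\{t\in\mathbb R^n:\sum t_i=0\}$, contained in $\{t_1>\dots>t_n\}$. Put
$$\Lambda_t=\operatorname{diag}(e^{t_1},\dots,e^{t_n}),\qquad s_k(t)=t_1+\dots+t_k.$$
A *sign matrix* is a diagonal matrix with entries $\pm1$. Matrices act on $\wedge^k\mathbb R^n$ in the usual way.

**Lemma 8.** *Given $\eta,p>0$, there are $R\in SO(n)$ and $N\ge1$ with the following property. Let $t\in\mathbb B$ and $T_i=\Sigma_i\Lambda_tR^{b_i}$, where the sign matrices $\Sigma_i$ and the digits $b_i\in\{0,1\}$ are adapted to a filtration. Suppose that each value of $b_i$ has conditional probability at least $p$ given the past. Then for $1\le k<n$ and every unit decomposable $\zeta\in\wedge^k\mathbb R^n$,*
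$$\mathbb E\log|T_N\cdots T_1\zeta|\ge N(s_k(t)-\eta).$$

*Proof.* Let $e_{\mathbf i}$ be the standard basis of $\wedge^k\mathbb R^n$, and let $e_*=e_1\wedge\dots\wedge e_k$. Write $\zeta=\zeta_*e_*+\zeta'$ with $\zeta'\perp e_*$. The matrix $\Sigma\Lambda_t$ multiplies $|\zeta_*|$ by $e^{s_k(t)}$. It contracts the ratio $|\zeta'|/|\zeta_*|$ by a factor less than one, uniformly on $\mathbb B$.

Choose $\gamma>0$ small, and then $R$ close to $\mathrm{Id}$. For every $k$, all possible $T_i$ then preserve the cone $\mathcal C=\{|\zeta'|\le\gamma|\zeta_*|\}$ and expand its vectors by at least $e^{s_k(t)-\eta/2}$. We also require $\langle Re_{\mathbf i},e_*\rangle\ne0$ for all $k$ and $\mathbf i$. This is possible because each of these minors is a non-zero analytic function on the connected group $SO(n)$.

We claim that there is $j_0$ such that, for each $t$ and each decomposable $\zeta\ne0$, some word of $j_0$ digits sends $\zeta$ into $\mathcal C$, whatever the signs are.

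Take a basis in echelon form of the subspace represented by $\zeta$. It shows that $\Lambda_t^j\zeta$ converges projectively to some $e_{\mathbf i}$. By compactness, a bounded number of zeros therefore brings $\zeta$ into a prescribed small projective ball around some $e_{\mathbf i}$. The signs do not matter, since they are isometries that commute with $\Lambda_t$ and fix each line $\mathbb Re_{\mathbf i}$. One digit $1$ then makes $|\zeta'|/|\zeta_*|$ uniformly bounded, by the choice of $R$. A bounded number of further zeros reaches $\mathcal C$. Padding with zeros proves the claim.

So the expected time to enter $\mathcal C$ is at most $j_0p^{-j_0}$. The $T_i^{\pm1}$ are uniformly bounded, so $\mathbb E\log|T_N\cdots T_1\zeta|\ge N(s_k(t)-\eta/2)-C$ with $C$ uniform. Take $N$ large. ∎

**Proposition 9.** *Let $f_0\in\mathcal E$ be smooth, let $O$ be a finite union of its periodic orbits, and let $\eta>0$. There is a composition $H$ of fibred flow maps, arbitrarily $C^0$-close to the identity and equal to it near $O$, such that $f_t=f_0\circ h_t$ satisfies*
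$$s_k(t)-\eta<L_k^-(f_t)\le L_k^+(f_t)<s_k(t)+\eta\qquad(1\le k<n)\tag{11}$$
*for all $t\in\mathbb B$.*

*Proof.* Take $R$ and $N$ from Lemma 8, for $\eta/2$ and $p=\min1/J_{f_0}$.

*The target derivative.* By Corollary 5, there is a finite regular partition $\{V_a\}$ with each $\overline{V_a}$ inside a small open ball $W_a$. On $W_a$ choose a smooth orthonormal frame $\sigma_a(x):\mathbb R^n\to T_xM$ and one inverse branch $g_a$ of $f_0$. Put $\sigma=\sigma_a$ on $V_a$, and let $D=\bigcup_ag_a(V_a)$. The set $D$ is regular, and $f_0$ maps it bijectively onto $M$.

Choose a finite regular partition $\{C_c\}$ with the following properties.

* Each point of $O$ is a piece by itself.
* Each piece lies in $D$ or in $M\setminus D$. Put $b_c=1$ in the first case and $b_c=0$ in the second.
* Each piece lies in a single set $V_a\cap f_0^{-1}V_{a'}$, and $\overline{C_c}$ lies in a volume ball $U_c$ with $\overline{U_c}\subset W_a\cap f_0^{-1}W_{a'}$.

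On $\overline{U_c}\times\mathbb B$ define
$$T_c(t)=\Sigma_c\Lambda_tR^{b_c},\qquad B_c(x,t)=\bar Df_0(x)^{-1}\,\sigma_{a'}(f_0x)\,T_c(t)^{\top}\,\sigma_a(x)^{-1}.$$
The determinant of $B_c$ is a constant $\pm1$. We choose the sign matrix $\Sigma_c$ so that it equals $1$.

Apply Proposition 7 with a small $\delta$. Each $h_t$ preserves every piece and is the identity near $O$. Below, $C$ and the $O(\cdot)$ terms may depend on all earlier choices, including $N$, but not on $\delta$ or $t$.

Fix $t$, and put $f=f_t$ and $K'=h_t^{-1}K$. The volume-preserving map $h_t$ conjugates $f$ to $h_t\circ f_0$. So there is $j$ with
$$\log L\cdot P_f^i1_{K'}<\delta\quad\text{on }M,\ \text{for all }i\ge j.\tag{12}$$
For $y\in C_c\setminus K'$, properties 1 and 3 of Proposition 7 give
$$\sigma(fy)^{-1}\,\bar Df(y)\,\sigma(y)=T_c(t)^\top+O(\delta).\tag{13}$$

*Lower bound.* Along the backward chain of $f$, put $T_i=T_c(t)$ when $x_i\in C_c$. Since $h_t(D)=D$, every point has exactly one $f$-preimage in $D$ and at least one outside $D$. Each preimage has probability at least $p$. So Lemma 8 applies.

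Use the frames $\sigma$ to identify cotangent spaces with $\mathbb R^n$. If none of $x_1,\dots,x_N$ lies in $K'$, then by (13) the numbers $\log|A_N\zeta|$ and $\log|T_N\cdots T_1\zeta|$ differ by at most $C\delta$. In every case they differ by at most $C\log L$. Hence $u(x)=\min_\zeta\mathbb E_x\log|A_N\zeta|$ satisfies
$$u\ge N(s_k(t)-\eta/2)-C\delta-C\log L\sum_{i=1}^NP_f^i1_{K'} .$$
By (12), if $\delta$ is small, then $P_f^iu\ge N(s_k(t)-3\eta/4)$ everywhere for all $i\ge j$. The Markov property gives
$$\mathbb E_x\log|A_{j+qN}\zeta|\ge\mathbb E_x\log|A_j\zeta|+\sum_{l=0}^{q-1}P_f^{j+lN}u(x).$$
Letting $q\to\infty$ yields $L_k^-(f)\ge s_k(t)-3\eta/4$.

*Upper bound.* Since $R$ and $\Sigma_c$ are orthogonal, $\|\wedge^kT_c(t)\|=e^{s_k(t)}$. So $v=\log\|\wedge^k\bar Df\|$ satisfies
$$v\le s_k(t)+C\delta+C\log L\cdot1_{K'}.$$
Also $\mathbb E_x\log\|A_q\|\le\sum_{i=1}^qP_f^iv(x)$. By (12), $L_k^+(f)\le s_k(t)+2C\delta$, which proves (11) for small $\delta$. ∎

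## 7. Proof of Theorem A

Put $\Delta=\sum\lambda_i$ and $\bar\lambda_i=\lambda_i-\Delta/n$.

**Step 1: the sum of the exponents.** We find a smooth $f_0\in\mathcal E$, homotopic to $g$ through coverings, with $\int\log J_{f_0}\,dm=\Delta$. If $g$ already has these properties, take $f_0=g$.

Otherwise, consider smooth functions $p>0$ with $\sum_{gy=x}p(y)=1$ for all $x$. The smooth probability measure $\mu_p=pJ_g\,m$ satisfies $g_*\mu_p=m$. By Moser's theorem [M], there is a diffeomorphism $\phi$ isotopic to the identity with $\phi_*m=\mu_p$. Then $f_0=g\circ\phi$ lies in $\mathcal E$, has $J_{f_0}=1/(p\circ\phi)$, and satisfies
$$\int\log J_{f_0}\,dm=-\int\sum_{gy=x}p(y)\log p(y)\,dm(x).$$
The right side equals $\log d$ for $p=1/d$. It tends to $0$ when $p$ tends almost everywhere to the indicator of a Borel set that $g$ maps bijectively onto $M$. Such $p$ are obtained by normalizing positive smooth approximations of that indicator. The set of allowed $p$ is convex, so every value in $(0,\log d]$ occurs.

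Composing $f_0$ with volume-preserving diffeomorphisms does not change $\int\log J_{f_0}\,dm$.

**Step 2: excluding domination.** Order the eigenvalues of a periodic orbit by decreasing modulus. Say that the orbit has *type $k$* if $1$ is not an eigenvalue, and the $k$-th and $(k+1)$-th eigenvalues form a non-real conjugate pair whose modulus differs from all the others. Having such an orbit is a $C^1$-open condition. It excludes a dominated splitting whose dominating bundle has dimension $k$.

We create orbits of types $1,\dots,n-1$ one at a time. Let $U$ be a small volume ball that avoids the orbits already created. Since $m(K)\le\operatorname{cap}_{F_0}(K)$ for Borel sets $K\subset M$, Lemma 3(ii) shows that almost every forward orbit is infinite. Apply Poincaré recurrence to the lift of $f_0$ to the orientation double cover. We obtain $x\in U$ with infinite orbit and $q\ge1$ such that $z=f_0^q(x)\in U$ and $\det Df_0^q(x)>0$ in the chart.

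The open set $U'=U\setminus\{f_0x,\dots,f_0^{q-1}x\}$ is connected. Consider fields $(\partial_jS)e_i-(\partial_iS)e_j$, where $S$ is a linear or quadratic function of the $j$-th coordinate, cut off inside $U'$. Their time-one maps realize small local translations, and every elementary matrix as the derivative at a fixed point. So a finite composition $h$ of them sends $z$ to $x$ with any prescribed derivative in $SL_n(\mathbb R)$.

The point $z$ is periodic for $f_0\circ h$. The derivative along its orbit is $Df_0^q(x)Dh(z)$, which can be any matrix with determinant $\det Df_0^q(x)$. Choose it of type $k$, and replace $f_0$ by $f_0\circ h$. This change is as $C^0$-small as we wish. Let $O$ be the union of the $n-1$ orbits so obtained.

**Step 3: the exact spectrum.** Let $\mathbb B$ be centred at $\bar\lambda$, with radius $\rho<\varepsilon/8$ so small that $\mathbb B\subset\{t_1>\dots>t_n\}$. Choose $\eta>0$ with $2\eta\sqrt n\le\rho$ and with $t_k-t_{k+1}>6\eta$ on $\mathbb B$ for all $k$. Then also $t_1>\eta$ on $\mathbb B$.

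For $t\in\mathbb B$, let $\mathcal W_t$ be the set of maps in $\mathcal E$ that satisfy the inequalities (11) and have periodic orbits of all types $1,\dots,n-1$. By semicontinuity of $L_k^\pm$, the set $\{(f,t):f\in\mathcal W_t\}$ is open in $\mathcal E\times\mathbb B$. Every map in $\mathcal W_t$ has the following properties.

* By Lemma 1(i), $|\bar\chi_i-t_i|\le2\eta$ almost everywhere.
* Hence $\chi_k-\chi_{k+1}>2\eta>L_k^+-L_k^-$. By Lemma 1(ii) and the continuity of $\int\log J_f\,dm$, all integrated exponents are continuous at this map.
* We have $L_1^->t_1-\eta>0$. As the Jacobian exceeds one, the map is coexpanding on average.
* It has no dominated splitting.

Proposition 9 gives a continuous family of smooth maps $f_t\in\mathcal W_t$. The map $\Xi(t)=\int\bar\chi(f_t)\,dm$ is continuous, takes values in the hyperplane $\{\sum t_i=0\}$, and satisfies $|\Xi(t)-t|\le\rho$. So $t\mapsto\bar\lambda+t-\Xi(t)$ sends $\mathbb B$ into itself. By Brouwer's theorem, $\Xi(t_*)=\bar\lambda$ for some $t_*\in\mathbb B$.

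Put $f=f_{t_*}$. By Theorem B it is ergodic, so its exponents are almost everywhere constant. Their sum is $\Delta$, and $\bar\chi_i=\bar\lambda_i$. Therefore $\chi_i=\lambda_i$.

**Step 4: the neighbourhood.** Let $\mathcal V$ be the set of $\tilde f\in\mathcal W_{t_*}$ with $\|\log J_{\tilde f}-\log J_f\|_\infty<\varepsilon/4$. Properties (b) and (c) were proved in Step 3.

For $\tilde f\in\mathcal V$ we have $|\bar\chi_i-\bar\lambda_i|\le2\rho$ almost everywhere. The sum $\sum\chi_i$ is the Birkhoff average of $\log J_{\tilde f}$. It lies within $\varepsilon/4$ of $\Delta$ when $\tilde f$ is ergodic, so Theorem B gives (a).

If $\Delta=\log d$, then $J_f\equiv d$ by (1), and the same bound on the sum holds without ergodicity. If also $n=2$, then (2) gives
$$C_\chi(\tilde f)\ge L_1^-(\tilde f)-\tfrac12\max\log J_{\tilde f}>\bar\lambda_1-\tfrac12\log d-\varepsilon=-\lambda_2-\varepsilon .$$
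This proves (d).

**Step 5: closeness and analyticity.** If $f_0=g$ in Step 1, then all later modifications are arbitrarily $C^0$-small.

Suppose also that $g$ is a linear map of $\mathbb T^n$. Then $f_t$ is $g$ composed with finitely many time-one maps of divergence-free fields that depend smoothly on $t$. Before applying Brouwer's theorem, replace each field by a Fejér mean of high order. These means are divergence-free trigonometric polynomials, continuous in $t$, and they converge in $C^1$ uniformly in $t$. By openness and compactness of $\mathbb B$, the new family still satisfies $f_t\in\mathcal W_t$. Steps 3 and 4 now produce a real analytic $f$. Running all the flows for a common time in $[0,1]$ gives a real analytic homotopy from $g$ to $f$. ∎
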